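\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\L{{\bf L}}
\def\bfx{{\bf x}}
\def\bfn{{\bf n}}
\def\ve{\varepsilon}
\def\vr{\varrho}
\def\O{{\cal O}}
\def\C{{\cal C}}
\def\D{{\cal D}}
\def\J{{\cal J}}
\def\K{{\cal K}}
\def\cS{{\cal S}}
\def\V{{\cal V}}
\def\dv{{\rm div}\,}
\def\co{{\rm co}\,}
\def\v{\vskip 0.8em}
\def\bel{\begin{equation}\label}
\def\eeq{\end{equation}}
\def\qedd{\hfill$\Box$\goodbreak\v}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Non-Uniqueness and Weak Instability for\\ Multidimensional Scalar Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
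\maketitle

\begin{abstract}
In one space dimension, the semigroup generated by a scalar conservation law is a contraction in $W^{-1,\infty}$. We prove that this stability breaks down in every higher dimension. For each $\ve>0$, the two-dimensional Burgers equation has a continuum of periodic entropy solutions which are bounded by $Ct^{-\ve}$ and take the same initial datum in $\C^{-\ve}$. For every smooth, non-affine flux in dimension $d\geq 2$, the solution with bounded data fails to be a H\"older continuous function of the data in negative norms, for any exponent. Hence neither vanishing viscosity nor any scheme based on cell averages has an algebraic convergence rate on bounded sets of $\L^\infty$. The proofs rely on a self-similar pattern of shocks, which carries information from arbitrarily small scales up to the unit scale.
\end{abstract}

\section{Introduction}
\label{s:1}

Consider the conservation law
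\bel{claw} u_t+\dv f(u)~=~0,\qquad\qquad f:\R\mapsto\R^d,\eeq
and let $S_t$ be Kruzhkov's semigroup of entropy solutions \cite{Kru}. This semigroup is contractive in $\L^1$ and, for sufficiently nonlinear fluxes, it regularizes the data. We ask how rough the data can be, and in how weak a sense they can be prescribed, if they are still to determine the solution.

For an analytic semigroup, the roughness of a datum is measured by the rate at which a strong norm of the solution blows up as $t\to0+$, see \cite{Henry}. Ancona, Bressan, Marconi and Talamini \cite{ABMT} proposed a nonlinear version of this theory. They studied intermediate domains of bounded data, for which the total variation blows up more slowly than $t^{-1}$. This approach has since produced a uniqueness theorem for $2\times2$ systems \cite{BMV}; see also \cite{CFK}.

The scale of fractional domains of an analytic semigroup also continues below the base space, to data of negative order. For $d=1$, the same is true of (\ref{claw}). Set
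$$\|w\|_{-1,\infty}~\doteq~\inf\bigl\{\|G\|_{\L^\infty}\,;~~w=\dv G\bigr\}.$$
A primitive of $u$ solves a Hamilton--Jacobi equation, and the comparison principle gives
\bel{1d}\|S_t\bar u-S_t\bar v\|_{-1,\infty}~\leq~\|\bar u-\bar v\|_{-1,\infty}\qquad\qquad(d=1).\eeq
For Burgers' equation it follows that an entropy solution with $\|u(t)\|_{\L^\infty}\leq Ct^{-\ve}$, $\ve<1/2$, is determined by its distributional limit as $t\to0+$. The $N$-wave with zero mass shows that the exponent $1/2$ is sharp. In the same norm, vanishing viscosity approximations and monotone schemes converge with order $1/2$ for every bounded datum \cite{CL}. Continuity in weak topologies goes back to Lax \cite{Lax}, and is the basis of the error analysis in \cite{NT}. Measure data are treated in \cite{LP}.

For $d\geq2$ the Hamilton--Jacobi structure is lost. The model case is the Burgers equation
\bel{Bur}u_t+\Big({u^2\over2}\Big)_x+\Big({u^3\over3}\Big)_y~=~0.\eeq
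Much of the one-dimensional theory survives here. Bounded data become fractionally differentiable \cite{LPT}, and integrable data become bounded \cite{Sil,SS}. Combining \cite{LPT} with the trace theorem in \cite{Vas}, one sees that $S_t$ is continuous from the weak$^*$ topology to $\L^1_{loc}$, on bounded sets of $\L^\infty$. One could thus expect a H\"older version of (\ref{1d}), and uniqueness for data of slightly negative order. We show that both are false. Below, $\T^2=\R^2/\Z^2$ and $\C^{-\ve}=B^{-\ve}_{\infty,\infty}$.

\begin{theorem}\label{t:1}
For every $\ve\in\,]0,1[$ there exist $\bar u\in\C^{-\ve}(\T^2)$ and entropy solutions $u^\alpha$, $\alpha\in[0,1]$, of (\ref{Bur}) on $]0,+\infty[\,\times\T^2$ such that
\bel{main}\|u^\alpha(t)\|_{\L^\infty}\,\leq\,Ct^{-\ve}\quad\hbox{for }0<t\leq1,\qquad\qquad\lim_{t\to0+}\|u^\alpha(t)-\bar u\|_{\C^{-\ve}}\,=\,0,\eeq
while the functions $u^\alpha(1)$ are pairwise distinct.
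\end{theorem}

These solutions satisfy $u^\alpha(t)=S_{t-s}u^\alpha(s)$ for all $0<s<t$. Therefore the semigroup has no continuous extension to $\C^{-\ve}$. For $\ve<1/3$, the flux and the characteristic speeds are integrable up to $t=0$. Each $u^\alpha$ is then a distributional solution of the Cauchy problem, and signals travel only a finite distance.

The same phenomenon affects bounded solutions, for all nonlinear fluxes. Given a compact interval $I$, call $\D(I)$ the set of measurable functions $\bar u:\R^d\mapsto I$. Let $B$ be the unit ball. We measure solutions in the very weak seminorm
$$\|w\|_*~\doteq~\sup\Big\{\int w\,\phi\,d\bfx\,;~~\phi\in\C^\infty_c(B),~|\nabla\phi|\leq1\Big\}~\leq~\|w\|_{\L^1(B)}\,.$$

\begin{theorem}\label{t:2}
Let $d\geq2$, and assume that $f\in\C^4(\R;\R^d)$ is not affine on $I$. Then there are no constants $C,\theta>0$ such that
\bel{hold}\|S_1\bar u-S_1\bar v\|_*~\leq~C\,\|\bar u-\bar v\|_{-1,\infty}^\theta\qquad\hbox{for all }\bar u,\bar v\in\D(I).\eeq
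\end{theorem}

Kuznetsov's error estimates \cite{Kuz} require a modulus of continuity of the data in $\L^1$. The next result shows that the regularizing effect of the equation cannot make up for it.

\begin{cor}\label{c:3}
In the setting of Theorem~\ref{t:2}, for $0<h\leq1$ let $R_h\bar u$ be either
\begin{itemize}
\item[(i)] the solution at time $1$ of $u_t+\dv f(u)=h\Delta u$ with datum $\bar u$, or
\item[(ii)] any function in $\L^1(B)$ which depends only on the averages of $\bar u$ over the cubes of a grid with mesh $h$.
\end{itemize}
Then, for every $\theta>0$,
$$\sup_{0<h\leq1}~\sup_{\bar u\in\D(I)}~h^{-\theta}\,\|R_h\bar u-S_1\bar u\|_*~=~+\infty.$$
\end{cor}

The mechanism is as follows. A small amount of mass, once absorbed by a shock, slides along it. Take a slightly corrugated shock, and place this mass on one of two neighboring plateaus. While the shock decays between two rarefactions, the normal distance between the plateaus grows linearly in time. Many shocks of this kind are then absorbed by a single shock, whose time scale is $\Lambda$ times longer. The two plateaus arrive at different times. Hence they deposit their mass at different places, which become two neighboring plateaus of the large shock. In this way a binary choice passes from one scale to the next, with no loss of mass. The price is that the small shocks must start with an amplitude $\lambda$ times larger. The key point is that $\lambda$ is an absolute constant, while $\Lambda$ is arbitrarily large.

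The idea of obtaining non-uniqueness by undoing a mixture, one scale at a time, comes from the examples of Depauw \cite{Dep} and Bressan \cite{B03}. These concern linear transport and multidimensional systems, where no $\L^1$ contraction is available. A cascade from high to low frequencies also underlies the result of Coiculescu and Palasek \cite{CP} for the Navier--Stokes equations. Earlier examples of non-uniqueness for scalar laws have other causes: a flux which is not Lipschitz continuous \cite{KP}, growth at spatial infinity \cite{GP}, or a flux depending on $\bfx$ \cite{GSV}. Measure data for (\ref{Bur}) are studied in \cite{Serre}. For the general theory we refer to \cite{Daf}.

Section~\ref{s:2} collects the known results that we use. In Section~\ref{s:3} we show that the support of a small perturbation follows the shocks with a definite tangential velocity. The self-similar solution is built in Section~\ref{s:4}, and one step of the cascade is analyzed in Section~\ref{s:5}. Theorem~\ref{t:1} is proved in Section~\ref{s:6}. Section~\ref{s:7} deals with bounded data.

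\section{Preliminaries}
\label{s:2}

Up to the end of Section~\ref{s:6} we only consider the equation (\ref{Bur}). We write $z=(t,x,y)$ and
$$F(u)\doteq\Big(u,{u^2\over2},{u^3\over3}\Big),\qquad A(u)\doteq(1,u,u^2),\qquad V(p,q)\doteq\Big(1,\,{p+q\over2},\,{p^2+pq+q^2\over3}\Big).$$
Thus $V(p,q)$ is the average of $A=F'$ between $q$ and $p$. A bounded function $u$ is an entropy subsolution if ${\rm div}_zF(\max\{u,\xi\})\leq0$ for all $\xi\in\R$. It is a supersolution if ${\rm div}_zF(\min\{u,\xi\})\geq0$ for all $\xi$, and an entropy solution if it is both. All such functions below are continuous in time, with values in $\L^1_{loc}$.

Besides $\L^1$ contraction, monotonicity and conservation of mass, we need the following facts.
\begin{itemize}
\item[{\bf (K)}] {\it Comparison} \cite{Kru}. If $v$ is a subsolution and $u$ is a supersolution, then
$${\rm div}_z\bigl([v-u]^+V(v,u)\bigr)~\leq~0.$$
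Integration over cones gives the following statement. Let $\K\subset\{1\}\times\R^2$ be compact and convex. Assume that $V(v,u)\in\K$ a.e.~on $\{v>u\}$, in a neighborhood of the cone $z-[0,r]\K$. Assume that $v\leq u$ on a neighborhood of the base $z-r\K$, within its time plane. Then $v\leq u$ on a neighborhood of $z$, which depends only on the cone and on the two given neighborhoods.

\item[{\bf (D)}] {\it Decay} \cite{Sil}. There is $\gamma>0$ such that $\|S_t\bar u\|_{\L^\infty}\leq C\|\bar u\|_{\L^1}^\gamma\,t^{-2\gamma}$ for all $\bar u\in\L^1\cap\L^\infty(\R^2)$. Here $C$ depends only on an upper bound for $\|\bar u\|_{\L^\infty}$.

\item[{\bf (R)}] {\it Regularity} \cite{LPT}. There are $\kappa\in\,]0,1[$ and $C$ such that, if $|\bar u|\leq1$, then the $\L^1$ norm of $S_1\bar u(\cdot+h)-S_1\bar u$ on any unit disc is $\leq C|h|^\kappa$.

\item[{\bf (V)}] {\it Viability} \cite[Chapter 4]{AC}. Let $\cS\subset\R^3$ be locally compact. Let $\V$ be an upper semicontinuous multifunction on $\cS$, with nonempty, compact, convex values. Assume that for every $z\in\cS$ there is $\zeta\in\V(z)$ with
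\bel{tan}\liminf_{r\to0+}~r^{-1}\,{\rm dist}(z-r\zeta,\,\cS)~=~0.\eeq
Then every point of $\cS$ is the terminal point of a solution of $\dot z\in\V(z)$, defined on a nontrivial interval, which remains in $\cS$.
\end{itemize}

The equation has a large group of symmetries. Given $c,x_0\in\R$ and $\lambda,\Lambda>0$, define $\Phi(t',x',y')=(t,x,y)$ by
\bel{sym}t={t'\over\Lambda}\,,\qquad x=x_0+ct+{\lambda\over\Lambda}\,x',\qquad y=2cx-c^2t+{\lambda^2\over\Lambda}\,y'.\eeq
The linear map $\Lambda\,D\Phi$ sends $A(\xi)$ to $A(c+\lambda\xi)$, and hence $V(p,q)$ to $V(c+\lambda p,c+\lambda q)$. If $u$ is an entropy solution, so is $c+\lambda\,u\circ\Phi^{-1}$. The same holds for the mirror image $-u(t,-x,y)$.

\begin{lemma}\label{l:sh}
Let $u^L>u^R$ be Lipschitz solutions on an open set, and let $\chi=\chi(t,y)$ be Lipschitz continuous. Set $u=u^L$ for $x<\chi$ and $u=u^R$ for $x>\chi$. Call $p,q$ the values of $u^L,u^R$ on the surface $x=\chi$, and $\bfn\doteq(-\chi_t,1,-\chi_y)$. Assume
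\bel{slope}|\chi_y|\cdot\max\{|p|,|q|\}~\leq~1/4\qquad\hbox{a.e.}\eeq
If $\bfn\cdot V(p,q)\leq0$ a.e., then $u$ is a supersolution. If $\bfn\cdot V(p,q)=0$ a.e., then $u$ is an entropy solution and
\bel{lax}\bfn\cdot A(p)\,\geq\,{p-q\over4}\,,\qquad\qquad\bfn\cdot A(q)\,\leq\,-{p-q\over4}\,.\eeq
\end{lemma}

{\bf Proof.} One has $V(\xi,q)-V(\xi',q)=(\xi-\xi')\bigl(0,\,{1\over2},\,{\xi+\xi'+q\over3}\bigr)$. By (\ref{slope}), the map $\xi\mapsto\bfn\cdot V(\xi,q)$ thus increases on $[q,p]$ with slope $\geq1/4$. The same is true of $\xi\mapsto\bfn\cdot V(p,\xi)$. The measure ${\rm div}_zF(\min\{u,\xi\})$ is carried by the surface. Its density vanishes for $\xi\leq q$. Otherwise it equals $-(\xi'-q)\,\bfn\cdot V(\xi',q)\geq0$, with $\xi'=\min\{\xi,p\}$. This proves the first statement. If $\bfn\cdot V(p,q)=0$, the supersolution $u$ is a weak solution, hence also a subsolution. The bounds (\ref{lax}) follow from the above monotonicity.\qedd

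\section{Propagation of small perturbations}
\label{s:3}

Let $W$ be a bounded entropy solution on a strip $[t_0,t_1]\times\R^2$, locally Lipschitz continuous outside a closed set $\J$. Open sets and neighborhoods are taken relative to this strip. Let $I(z)$ be the closed interval between the essential lower and upper limits of $W$ at $z$.

We say that $z\in\J$ is {\it flat} if, in a neighborhood of $z$, the set $\J$ is a surface $x=X(t)$ and
$$W=u^L(t,x)\quad\hbox{for }x<X(t),\qquad\qquad W=u^R(t,x)\quad\hbox{for }x>X(t).$$
Here $u^L>u^R$ are Lipschitz solutions on the whole neighborhood, independent of $y$. At a flat point we write $V(z)\doteq V\bigl(u^L(z),u^R(z)\bigr)$.

Let $K$ be a compact subset of the plane $\{t=t_0\}$, and let $\bar t\in\,]t_0,t_1[\,$. We assume
\begin{itemize}
\item[{\bf (H)}] {\it If $z\notin\J$ has time coordinate $t>\bar t$, then the backward characteristic $s\mapsto z-sA(W(z))$ reaches the plane $\{t=t_0\}$ without meeting $\J\cup K$.}
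\end{itemize}
By a {\it path} we mean a Lipschitz curve $t\mapsto z(t)=(t,x(t),y(t))$, starting in $K$ and possibly reduced to a point, such that
\begin{itemize}
\item[(a)] $\dot z(t)\in\co A\bigl(I(z(t))\bigr)$ for a.e.~$t$;
\item[(b)] $z(t)\in\J$ for all $t>\bar t$;
\item[(c)] $\dot z(t)=V(z(t))$ for a.e.~$t>\bar t$ such that $z(t)$ is flat.
\end{itemize}

\begin{prop}\label{p:conf}
Assume {\bf (H)}. Let $\Omega$ be an open set containing all paths, and let $M>0$. Then there exists $m>0$ with the following property. If $\bar w$ is supported in $K$, with $0\leq\bar w\leq M$ and $\|\bar w\|_{\L^1}\leq m$, then the function
$$w(t)~\doteq~S_{t-t_0}\bigl(W(t_0)+\bar w\bigr)-W(t)$$
has compact support contained in $\Omega$.
\end{prop}

{\bf Proof.} {\bf 1.} If not, there are solutions $v_n=W+w_n\geq W$ as above, with $\|w_n(t)\|_{\L^1}=\|\bar w_n\|_{\L^1}\to0$, such that ${\rm supp}\,w_n\not\subset\Omega$. The $v_n$ are uniformly bounded. By finite propagation speed, all these supports lie in one compact set.

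Call $\cS$ the set of points $z$ such that every neighborhood of $z$ meets ${\rm supp}\,w_n$ for infinitely many $n$. Then $\cS$ is compact, $\cS\not\subset\Omega$, and $\cS\cap\{t=t_0\}\subset K$. Any compact set disjoint from $\cS$ has a neighborhood where $v_n=W$ for all large $n$. We will reach a contradiction by showing that every point of $\cS$ lies on a path.
\v
{\bf 2.} Fix $z=(t,x,y)$ with $t>t_0$, and $\vr>0$. Let $I_\vr$ be the closed $\vr$-neighborhood of $I(z)$. We claim that, on a fixed neighborhood of $z$, both $W$ and $v_n$ take values in $I_\vr$ for all large $n$.

Since $v_n\geq W$, only the upper bound on $v_n$ needs a proof. Set $c=\max I(z)+\vr/2$, so that $W\leq c$ near $z$. For a fixed small $r>0$, by {\bf (K)} we have
$$v_n(t')~\leq~S_{t'-t+r}\bigl(c+w_n(t-r)\bigr)\qquad\hbox{near }z.$$
By {\bf (D)} and the symmetry (\ref{sym}) with $\lambda=\Lambda=1$, the right hand side converges to $c$, uniformly for $t'\geq t-r/2$. This proves the claim.
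\v
{\bf 3.} Assume in addition that $z\in\cS$. For all small $r$, the set $\cS$ must meet $z-r\,\co A(I_\vr)$. Otherwise, step {\bf 2} and {\bf (K)} would give $v_n=W$ on a fixed neighborhood of $z$, for all large $n$. Letting $\vr\to0$, we obtain (\ref{tan}) for some $\zeta\in\co A(I(z))$.

The multifunction $z\mapsto\co A(I(z))$ is upper semicontinuous. We apply {\bf (V)} on $\cS\cap\{t>t_0\}$ and extend the curves backward as far as possible. Since $\cS$ is compact, each of its points is joined to $K$ by a curve in $\cS$ satisfying (a). Outside $\J$, this inclusion reduces to the equation $\dot z=A(W(z))$, with locally Lipschitz right hand side. Its solutions are the characteristics. Hence {\bf (H)} implies
\bel{SJ}\cS\cap\{t>\bar t\}~\subset~\J.\eeq

{\bf 4.} Let now $z=(t,x,y)\in\cS$ be flat, with $t>\bar t$. Set $p=u^L(z)$ and $q=u^R(z)$. We claim that, on a fixed neighborhood of $z$,
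\bel{vuL}v_n~\leq~u^L\qquad\hbox{for all large }n.\eeq
Indeed, by step {\bf 2}, at points near $z$ where $v_n>u^L$ we have
$$V(v_n,u^L)~\in~\K~\doteq~\co A\bigl([p-\vr,\,p+\vr]\bigr).$$
The shock speed at $z$ is $(p+q)/2<p$. For $\vr$ and $r$ small, the compact set $z-r\K$ thus lies strictly to the left of the shock. By (\ref{SJ}) it is disjoint from $\cS$, so that $v_n=W=u^L$ near this set. The claim follows from {\bf (K)}.
\v
{\bf 5.} At the same flat point, we now prove (\ref{tan}) with $\zeta=V(z)$. Call $\omega$ the third component of $V(z)$. Given $\vr>0$, choose a neighborhood $N\subset\{t>\bar t\}$ of $z$ on which $W$ has the flat structure, (\ref{vuL}) holds, and the third component $V_3$ of $V(u^L,u^R)$ satisfies $|V_3-\omega|\leq\vr$. By (\ref{SJ}), it suffices to show that for all small $r$ the set $\cS\cap N$ contains a point $(t-r,x',y')$ with
\bel{near}|y'-y+\omega r|~\leq~3\vr r.\eeq
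Assume that there is no such point. Let $L$ be a Lipschitz constant for $u^L$ and $u^R$. For $a>0$, define
$$E(t',y')~\doteq~a\,e^{L(t'-t)}\Big[\,\bigl|y'-y+\omega(t-t')\bigr|-\vr(t-t')-\vr r\Big]^+.$$
Let $\widehat W$ be equal to $u^L$ on the left of the surface $x'=X(t')+E(t',y')$, and to $u^R$ on the right. On this surface, since $\dot X=(u^L+u^R)(t',X)/2$, we have
$$\dot X+E_{t'}+V_3\,E_{y'}~\geq~\dot X+LE~\geq~{u^L+u^R\over2}\,.$$
If $a$ is small, Lemma~\ref{l:sh} shows that $\widehat W\geq W$ is a supersolution on $N$.

For $r$ small, the full cone of dependence of $z$, down to time $t-r$, has a compact neighborhood inside $N$. At time $t-r$, the points of $\cS$ in this neighborhood lie on the shock and violate (\ref{near}). At these points $E\geq a\,e^{-Lr}\vr r$. Near them, $\widehat W=u^L\geq v_n$. Away from them, $v_n=W\leq\widehat W$ for $n$ large. By {\bf (K)}, we obtain $v_n\leq\widehat W$ on a fixed neighborhood of $z$. But $E=0$ near $z$. Hence $v_n=W$ there, contrary to $z\in\cS$.
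\v
{\bf 6.} Define $\V(z)=\{V(z)\}$ at the flat points of $\cS$ with $t>\bar t$, and $\V(z)=\co A(I(z))$ at the other points of $\cS$. The first set is relatively open, and on this set $V$ is a continuous selection of $\co A(I(\cdot))$. Hence $\V$ is upper semicontinuous. By steps {\bf 3} and {\bf 5} we can apply {\bf (V)} once again. In view of (\ref{SJ}), every point of $\cS$ lies on a path. This contradicts $\cS\not\subset\Omega$.\qedd

\section{A self-similar solution}
\label{s:4}

The construction depends on three parameters: a small number $\beta>0$, a large number $\lambda\geq1300/\beta$, and a large integer $Q$. From now until the end of Section~\ref{s:5}, $\O(1)$ stands for a quantity bounded by an absolute constant. The numbers $\beta$ and $\lambda$ will be fixed once and for all, and {\it every sufficiently large $Q$ will be admissible}. We set
\bel{par}\Lambda\doteq\lambda^2Q,\qquad\qquad\delta\doteq{\lambda\over\Lambda}={1\over\lambda Q}\,,\qquad\qquad\ell\doteq{\delta\over3}\,.\eeq
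For $k\in\Z$ and $b\in\{0,1\}$, the {\it plateau} with center $c_{k,b}\doteq(k-b/2)\ell$ is the interval $|\eta-c_{k,b}|\leq\ell/8$. Let $\psi$ be the continuous, $\ell$-periodic function which equals $b/\Lambda$ on each such plateau and is affine on the intervals in between. On these intervals, which we call {\it ramps}, one has $|\psi'|=12/\lambda$.

\subsection{The building block}

Consider the two rarefaction waves
$$u^L(t,x)\doteq\min\Big\{2,\,{[x+5]^+\over t}\Big\},\qquad\qquad u^R(t,x)\doteq-\min\Big\{1,\,{[7-x]^+\over t}\Big\}.$$
Notice that $u^L>u^R$ everywhere. For $\sigma\in[0,1/\Lambda]$, define the curve $t\mapsto(X(t,\sigma),Y(t,\sigma))$, $0\leq t\leq2\Lambda$, by requiring that $X=Y=0$ at $t=2+\sigma$ and
\bel{XY}(1,\dot X,\dot Y)~=~\left\{\begin{array}{cl}V(2,1)&\quad\hbox{if }t<2+\sigma,\\[1mm]V\bigl(u^L(t,X),\,u^R(t,X)\bigr)&\quad\hbox{if }t>2+\sigma.\end{array}\right.\eeq
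Along the first part of the curve, $X<0$ and $u^L=2$. Along the second part, the quantity
$$P(t,X)~\doteq~\int_{-\infty}^Xu^L(t,x)\,dx+\int_X^{+\infty}u^R(t,x)\,dx$$
is constant, equal to $-3\sigma/2$. The function $P$ is strictly increasing in $X$. Moreover, $P(t,0)$ equals $3-3t/2$ for $t\leq5/2$, is $\leq-3/4$ for $5/2\leq t\leq7$, and equals $-12/t$ for $t\geq7$. Therefore $X>0$ for $2+\sigma<t\leq2\Lambda$. When $X$ lies inside both fans, $P=12(X-1)/t$. This yields
\bel{late}X(t,\sigma)=1-{\sigma t\over8}\,,\qquad\qquad\dot Y(t,\sigma)={\sigma^2\over64}+{12\over t^2}\,,\qquad\qquad7\leq t\leq2\Lambda.\eeq
For $t\leq7$, the curves depend on $\sigma$ in a Lipschitz way, with an absolute constant. Together with (\ref{late}), this implies
\bel{dsig}|\partial_\sigma X|=\O(1)\cdot(1+t),\qquad\qquad|\partial_\sigma Y|=\O(1),\qquad\qquad0\leq t\leq2\Lambda.\eeq
Setting $Y_\infty\doteq Y(7,0)+12/7$, we also have
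\bel{Yinf}Y(t,\sigma)~=~Y_\infty+\O(1)\cdot\Lambda^{-1},\qquad\qquad\Lambda/2\leq t\leq2\Lambda.\eeq

Consider now the surface
$$\Gamma~\doteq~\Big\{\bigl(t,\;X(t,\psi(\eta)),\;\eta+Y(t,\psi(\eta))\bigr)\,;~~0\leq t\leq2\Lambda,~~\eta\in\R\Big\}.$$
We call $\eta$ the {\it label} of a point of $\Gamma$. By (\ref{dsig}), the map $\eta\mapsto\eta+Y(t,\psi(\eta))$ has derivative $1+\O(1)/\lambda$. For $\lambda$ large, $\Gamma$ is thus a Lipschitz graph $x=\chi(t,y)$, with $|\chi_y|=\O(1)\cdot(1+t)/\lambda$. It crosses the plane $x=0$ along the curve $t=2+\psi(y)$. Define
\bel{Zdef}Z(t,x,y)~\doteq~\left\{\begin{array}{cl}u^L(t,x)&\quad\hbox{if }x<\chi(t,y),\\[1mm]1&\quad\hbox{if }\chi(t,y)<x<0,\\[1mm]u^R(t,x)&\quad\hbox{if }x>\max\{\chi(t,y),0\}.\end{array}\right.\eeq
This function jumps across $\Gamma$ and across the {\it wall} $\{x=0,~t\leq2+\psi(y)\}$. The wall is a stationary shock between the states $1$ and $-1$. On $\Gamma$, the Rankine--Hugoniot condition holds by (\ref{XY}). The states on the two sides of $\Gamma$ have size $\O(1)/(1+t)$, so that (\ref{slope}) holds for $\lambda$ large. The curve where the two shocks merge is negligible. By Lemma~\ref{l:sh}, $Z$ is an entropy solution for $0<t\leq2\Lambda$. It satisfies
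\bel{Zb}Z=0~~\hbox{for }x\notin[-5,7],\qquad-1\leq Z\leq2,\qquad|Z|\leq7/t~~\hbox{for }t\geq7.\eeq

\subsection{Inserting small copies}

For each integer $0\leq i\leq\beta/(13\delta)$, set $d_i\doteq1+13\delta i\in[1,1+\beta]$. Let $\Phi_i$ be the map (\ref{sym}) with $c=1$ and $x_0=-d_i-\delta$, namely
\bel{Phi}t={t'\over\Lambda}\,,\qquad x=t-d_i+\delta(x'-1),\qquad y=2x-t+{y'\over Q}\,.\eeq
It maps the region $-5\leq x'\leq7$ onto the {\it cell} $|x-t+d_i|\leq6\delta$. These cells are disjoint. They meet the plane $x=0$ only for
\bel{times}1-6\delta~\leq~t~\leq~1+\beta+6\delta,\eeq
and we can assume that this interval is contained in $]1/2,\,3/2[\,$. The parts of the cells where $x<0$ lie in the region where $Z=1$. Their mirror images lie in the region where $Z=-1$.

Call ${\cal F}$ the family of bounded entropy solutions on $]0,2\Lambda]\times\R^2$ which are $\ell$-periodic in $y$, vanish for $x\notin[-5,7]$, and coincide with $Z$ for $t\geq3/2$. Given $u\in{\cal F}$, define
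$$u^\sharp~\doteq~1+\lambda\sum_iu\circ\Phi_i^{-1},\qquad\qquad0<t\leq2.$$
Since the cells are disjoint, $u^\sharp$ is an entropy solution. For $t\geq1/2$ it is piecewise Lipschitz, and (\ref{Zb}) gives
\bel{small}|u^\sharp-1|~\leq~14\,\delta.\eeq
Let ${\cal T}u$ be equal to $u^\sharp$ on the parts of the cells where $x<0$, to $-u^\sharp(t,-x,y)$ on their mirror images, and to $Z$ elsewhere. The traces of ${\cal T}u$ on the wall have the form $p,-p$, with $p>0$. Hence the wall is still an admissible stationary shock; this is the only purpose of the mirror images. Since $Q$ is an integer, ${\cal T}u$ is $\ell$-periodic in $y$. Therefore ${\cal T}u\in{\cal F}$.

Set $U_j\doteq{\cal T}^jZ$. By induction, $U_{j+1}=U_j$ for $t\geq{3\over2}\Lambda^{-j}$, and $\|U_{j+1}\|_{\L^\infty}\leq2+\lambda\|U_j\|_{\L^\infty}$. The limit $U\doteq\lim_jU_j$ is thus an entropy solution for $0<t\leq2\Lambda$, and
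\bel{Ub}\|U(t)\|_{\L^\infty}~\leq~4\lambda^j\qquad\hbox{for }t\geq t_j\doteq7\Lambda^{-j}.\eeq
Moreover, setting $D\doteq\{0<t\leq7,~-5<x<7\}$, we have
\bel{self}\Phi_i(D)\subset D,\qquad\qquad U\circ\Phi_i~=~1+\lambda U\quad\hbox{on }D.\eeq

\section{Transfer of mass between two scales}
\label{s:5}

In the plane $\{t=7\}$, consider the rectangles
$$K_{k,b}~\doteq~\Big\{(7,x,y)\,;~~\bigl|x-X(7,b/\Lambda)\bigr|\leq{\ell\over200}\,,\quad\bigl|y-Y(7,b/\Lambda)-c_{k,b}\bigr|\leq{\ell\over16}\Big\}.$$
Each one is centered on a plateau of $\Gamma$. By (\ref{dsig}) they are pairwise disjoint for $\lambda$ large, because $1/\Lambda=3\ell/\lambda$.

We now select the plateaus of the small copies which will feed a given plateau of $\Gamma$. Define
\bel{gdef}g(i,k')~\doteq~{2\over3}-{4\over3}\,d_i+{k'\ell+Y_\infty\over Q}\,.\eeq
For each $i$ and $Q\geq100$, at least $Q/100$ integers $k'$ satisfy $|g(i,k')|\leq\ell/100$. The number of indices $i$ is at least $\beta\lambda Q/13\geq100\,Q$. We can thus choose a set ${\cal Z}(0)$ of exactly $Q^2$ such pairs. Let
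$${\cal Z}(k)~\doteq~\bigl\{(i,k'+Qk)\,;~~(i,k')\in{\cal Z}(0)\bigr\}.$$
Then
\bel{Zk}|g(i,k')-k\ell|~\leq~\ell/100\qquad\hbox{for all }(i,k')\in{\cal Z}(k).\eeq
In particular, the sets ${\cal Z}(k)$ are disjoint. It is essential that they do not depend on $b$.

\begin{lemma}\label{l:step}
Let $\beta$, $1/\lambda$ and $1/Q$ be smaller than a suitable absolute constant, with $\lambda\geq1300/\beta$. Then there exists $m>0$ such that the following holds, for all $k\in\Z$ and $b\in\{0,1\}$. Let $0\leq\bar w\leq4\lambda$ be supported in
$$K~\doteq~\bigcup_{(i,k')\in{\cal Z}(k)}\Phi_i(K_{k',b}),$$
with $\|\bar w\|_{\L^1}\leq m$. For $t_1\leq t\leq7$, set $w(t)=S_{t-t_1}\bigl(U(t_1)+\bar w\bigr)-U(t)$. Then $w$ has compact support in $D$. Moreover, $w(7)$ is supported in $K_{k,b}$ and satisfies $0\leq w(7)\leq4$.
\end{lemma}

{\bf Proof.} {\bf 1.} By periodicity, it suffices to find $m$ for one fixed pair $(k,b)$. We apply Proposition~\ref{p:conf} to $W=U$ on the time interval $[7/\Lambda,\,7]$, where $U={\cal T}Z$. The set $\J$ is the union of $\Gamma$, the wall, the surfaces $\Phi_i(\Gamma)\cap\{x\leq0\}$ and their mirror images. We take $\bar t=(7+\ell/100)/\Lambda$.

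No characteristic issues forward from a point of $\J$ into its complement. At points of the wall with $t<2+\psi(y)$, this is true because $U\geq1/2$ on the left and $U\leq-1/2$ on the right. At all other points it follows from (\ref{lax}), transported by the symmetries. Hence a backward characteristic starting outside $\J$ never meets $\J$.

In the variables $(t',x',y')$ of (\ref{Phi}), a characteristic starting in $K_{k',b}$ approaches the plateau with relative speed $\geq1/2$. It therefore hits $\Gamma$ no later than $t'=7+\ell/100$. This proves {\bf (H)}.
\v
{\bf 2.} Consider a path starting in $\Phi_i(K_{k',b})$, with $(i,k')\in{\cal Z}(k)$. We follow it for as long as it is defined. In the primed variables, by (a) and (\ref{Zb}), its velocity satisfies $|\dot x'|\leq1$ and $0\leq\dot y'\leq1$ up to time $\bar t$. By (b), at time $\bar t$ it thus lies on $\Phi_i(\Gamma)$, at a point whose label $\eta'$ satisfies
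$$|\eta'-c_{k',b}|~\leq~{\ell\over16}+{\ell\over100}~<~{\ell\over8}\,.$$
All points of $\Phi_i(\Gamma)\cap\{x<0\}$ with label in the interior of a plateau are flat. By (c), the label $\eta'$ remains constant until the path reaches the wall.

By (\ref{late}) and (\ref{Phi}), the curve of $\Phi_i(\Gamma)$ with label $\eta'$ crosses the plane $x=0$ at the point
\bel{cross}t~=~{d_i\over1-\lambda\psi(\eta')/8}\,,\qquad\qquad y~=~-t+{\eta'+Y\bigl(\Lambda t,\psi(\eta')\bigr)\over Q}\,.\eeq
In our case $\lambda\psi(\eta')=b\delta$. Using (\ref{Yinf}), the point $(t_*,0,y_*)$ where the path arrives satisfies
\bel{arr}t_*=d_i+{b\delta\over8}+\O(1)\cdot(\beta+\delta)\delta,\qquad y_*=-t_*+{k'\ell+Y_\infty\over Q}+\O(1)\cdot{\delta\over Q}\,.\eeq

{\bf 3.} By (a) and the sign of $U$ on the two sides of the wall, the path now remains on the wall as long as $t<2+\psi(y)$. We claim that during this time it is at a flat point, with finitely many exceptions.

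The points of this part of the wall which are not flat lie on the curves (\ref{cross}), where $i$ is any index and $\eta'$ ranges over $\R$. These curves form a locally finite family of arcs, one for each plateau and one for each ramp. On the arc of a plateau, $t$ is constant, so the path meets it at most once. On the arc of a ramp, $|\psi'|=12/\lambda$. By (\ref{cross}), (\ref{late}) and (\ref{dsig}),
$${3\over2}~\leq~\Big|{dt\over d\eta'}\Big|~\leq~2,\qquad\qquad\Big|{d(y+t)\over d\eta'}\Big|~=~{\O(1)\over Q}\,.$$
For $Q$ large, along this arc $y+t$ is a function of $t$ with Lipschitz constant $<1$. Along a path, instead, $\frac{d}{dt}(y+t)\geq1$, because the third component of $A$ is nonnegative. Hence the path also meets this arc at most once, which proves the claim.
\v
{\bf 4.} By (c), on the wall we have $\dot y=p^2/3$ a.e., where $p$ is the left trace of $U$. By (\ref{small}), $|p-1|\leq14\delta$ during the time interval (\ref{times}), while $p=1$ afterwards. The path therefore reaches the end of the wall at a point $(2+\psi(\eta),0,\eta)$, with
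$$\eta~=~y_*+{2+\psi(\eta)-t_*\over3}+\O(1)\cdot(\beta+\delta)\delta.$$
We insert (\ref{arr}), and recall that $\psi\leq\delta/\lambda$ and ${4\over3}\cdot{\delta\over8}={\ell\over2}$. This gives
\bel{key}\eta~=~g(i,k')-{b\ell\over2}+\O(1)\cdot\Big(\beta+{1\over\lambda}+{1\over Q}\Big)\ell.\eeq
If $\beta$, $1/\lambda$ and $1/Q$ are small enough, (\ref{Zk}) and (\ref{key}) imply $|\eta-c_{k,b}|<\ell/16$.

From this time on, the path lies on $\Gamma$, at flat points. Its label $\eta$ remains constant. At time $t=7$ it is thus in the interior of $K_{k,b}$.
\v
{\bf 5.} We have shown that all paths are contained in the relatively open set
$$\Omega~\doteq~\{t_1\leq t<7,~-5<x<7\}\,\cup\,{\rm int}\,K_{k,b}\,,$$
where the interior is taken in the plane $\{t=7\}$. The statements about the support now follow from Proposition~\ref{p:conf}. Finally, $-1\leq U\leq2$ for $t\geq2$. By comparison and {\bf (D)}, for $m$ small we have
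$$U(7)+w(7)~\leq~S_5\bigl(2+w(2)\bigr)~\leq~3.$$
Hence $w(7)\leq4$.\qedd

\section{Non-uniqueness}
\label{s:6}

{\bf Proof of Theorem~\ref{t:1}.} {\bf 1.} Fix $\beta$ and $\lambda$ as in Lemma~\ref{l:step}. Then choose $Q$ so large that
$$\ve_0~\doteq~{\ln\lambda\over\ln\Lambda}~<~{\ve\over3}\,.$$
Let $m$ be given by the lemma. We can assume that $m$ is smaller than the area of the rectangles $K_{k,b}$. From now on, constants $C$ may depend on these choices.

A {\it chain} of length $j\geq0$ is a sequence $\pi=\bigl((i_1,k_1),\ldots,(i_j,k_j)\bigr)$ with $(i_n,k_n)\in{\cal Z}(k_{n-1})$ for every $n$, where $k_0\doteq0$. There are $Q^{2j}$ such chains. Set
$$\Phi_\pi\doteq\Phi_{i_1}\circ\cdots\circ\Phi_{i_j}\,,\qquad\qquad K^\pi_b\doteq\Phi_\pi(K_{k_j,b})\subset\{t=t_j\}.$$
Since the sets ${\cal Z}(k)$ are disjoint, a chain is determined by $i_1,\ldots,i_j$ and $k_j$. It follows that, for fixed $j$, the sets $K^\pi_b$ are pairwise disjoint. By (\ref{self}), on $D$ the function $U\circ\Phi_\pi-\lambda^jU$ is constant. By (\ref{Phi}), the affine map $\Phi_\pi$ multiplies areas in each time plane by $(\delta/Q)^j=\lambda^{-j}Q^{-2j}$, and
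\bel{lip}{\rm Lip}(\Phi_\pi)~\leq~(2/Q)^j.\eeq

Fix $\alpha\in[0,1]$, and set $m_0=(1-\alpha)m$, $m_1=\alpha m$. Call ${\cal W}^\alpha_j$ the set of functions $w$, supported in the union of the $K^\pi_b$ over the chains of length $j$, such that
\bel{load}0\,\leq\,w\,\leq\,4\lambda^j,\qquad\qquad\int_{K^\pi_b}w\,dxdy~=~m_b\,Q^{-2j}\quad\hbox{for all }\pi,b.\eeq
This set is nonempty, as one sees by taking $w$ constant on each $K^\pi_b$.
\v
{\bf 2.} We claim that
\bel{ind}w\in{\cal W}^\alpha_{j+1}\qquad\Longrightarrow\qquad\widehat w\,\doteq\,S_{t_j-t_{j+1}}\bigl(U(t_{j+1})+w\bigr)-U(t_j)~\in~{\cal W}^\alpha_j.\eeq
For a chain $\pi$ of length $j$, let $w^\pi_b$ be the restriction of $w$ to the $Q^2$ sets $K^{\pi'}_b$ such that $\pi'$ extends $\pi$. Let $\widehat w^\pi_b$ be defined as in (\ref{ind}), with $w^\pi_b$ in place of $w$.

The function $\lambda^{-j}w^\pi_b\circ\Phi_\pi$ has integral $m_b\leq m$, and satisfies the assumptions of Lemma~\ref{l:step} with $k=k_j$. The resulting perturbation has compact support in $D$. Multiplying it by $\lambda^j$, transporting it by $\Phi_\pi$ and adding it to $U$, we thus obtain an entropy solution on the whole plane. By uniqueness, $\widehat w^\pi_b$ is supported in $K^\pi_b$ and takes values in $[0,4\lambda^j]$. Its integral is $m_bQ^{-2j}$.

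By comparison, $\widehat w\geq\widehat w^\pi_b\geq0$ for all $\pi,b$. Since the supports are disjoint, $\widehat w\geq\sum_{\pi,b}\widehat w^\pi_b$. The two sides have the same integral $m$, so they are equal. This proves (\ref{ind}).
\v
{\bf 3.} For each $N$, choose $w_N\in{\cal W}^\alpha_N$ and let
$$v_N(t)~\doteq~S_{t-t_N}\bigl(U(t_N)+w_N\bigr),\qquad\qquad t_N\leq t\leq7.$$
By (\ref{ind}), $v_N(t_j)-U(t_j)\in{\cal W}^\alpha_j$ for all $j\leq N$. By (\ref{Ub}) and the maximum principle, $|v_N(t)|\leq8\lambda^j$ for $t\geq t_j$.

In Lemma~\ref{l:step}, both $K$ and the support of $w$ lie within a bounded distance from $K_{k,b}$. Using (\ref{lip}) and summing a geometric series, we see that all the functions $v_N-U$ are supported in one bounded subset of $D$. By {\bf (R)}, rescaled by means of (\ref{sym}), and a diagonal argument, along a subsequence $v_N(t_j)-U(t_j)$ converges in $\L^1$ for every $j$. By $\L^1$ contraction, $v_N-U$ then converges at every time $t\in\,]0,7]$. In the limit we obtain an entropy solution $u^\alpha$, which equals $U$ outside a bounded set independent of $\alpha$, and satisfies
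\bel{lim}\|u^\alpha(t)\|_{\L^\infty}\leq Ct^{-\ve_0},\qquad\qquad u^\alpha(t_j)-U(t_j)\in{\cal W}^\alpha_j\quad\hbox{for all }j\geq0.\eeq
Taking $j=0$, the integral of $u^\alpha(7)-U(7)$ over $K_{0,1}$ equals $\alpha m$. Hence the functions $u^\alpha(7)$ are pairwise distinct.
\v
{\bf 4.} By the equation and (\ref{lim}), for $0<s<t\leq1$ we have
\bel{weak}\|u^\alpha(t)-u^\alpha(s)\|_{-1,\infty}~\leq~Ct^{1-3\ve_0}.\eeq
Therefore $u^\alpha(t)$ has a distributional limit $\bar u^\alpha$ as $t\to0+$. By (\ref{load}), the difference $u^\alpha(t_j)-u^0(t_j)$ has zero integral on each set $K^\pi_0\cup K^\pi_1$, and vanishes outside these sets. Its $\L^1$ norm is $\leq2m$. By (\ref{lip}), for every test function $\phi$ we obtain
$$\Big|\int\bigl(u^\alpha(t_j)-u^0(t_j)\bigr)\phi\,dxdy\Big|~\leq~Cm\,(2/Q)^j\,\|\nabla\phi\|_{\L^\infty}~\to~0.$$
Hence $\bar u^\alpha=\bar u$ does not depend on $\alpha$.
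\v
{\bf 5.} A norm on $\C^{-\ve}$ is given by $\sup_{0<r\leq1}r^\ve\|\rho_r*u\|_{\L^\infty}$, where $\rho_r$ is the Gaussian kernel of width $r$. For $t\leq r$, (\ref{weak}) yields
$$\|\rho_r*(u^\alpha(t)-\bar u)\|_{\L^\infty}~\leq~Cr^{-1}t^{1-3\ve_0}.$$
For $r\leq t$, the same norm is bounded by
$$\|u^\alpha(t)-u^\alpha(r)\|_{\L^\infty}+\|\rho_r*(u^\alpha(r)-\bar u)\|_{\L^\infty}~\leq~Cr^{-3\ve_0}.$$
These two estimates give $\|u^\alpha(t)-\bar u\|_{\C^{-\ve}}\leq Ct^{\ve-3\ve_0}$.
\v
{\bf 6.} It remains to pass to the torus. All the $u^\alpha$ vanish for $x\notin[-5,7]$. For $|y|$ large they coincide with $U$, which is $\ell$-periodic. Choose $L$ large, such that $L^2/7$ is a multiple of $\ell$. Restrict $u^\alpha$ to the rectangle $|x|\leq L/2$, $|y|\leq L^2/14$, and extend it periodically. This gives an entropy solution, to which the previous estimates still apply. The change of variables
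$$(t,x,y,u)~\mapsto~\bigl(t/7,\;x/L,\;7y/L^2,\;7u/L\bigr)$$
is of the form (\ref{sym}). It turns both periods, and the final time, into $1$. For $t>1$ we continue the solutions by the semigroup.\qedd

\section{Bounded initial data}
\label{s:7}

At small amplitudes, a smooth flux with $f''$ and $f'''$ linearly independent is close to the flux in (\ref{Bur}). We will reduce the amplitude of the solutions in Theorem~\ref{t:1}, at a cost which is an arbitrarily small power of the initial distance.
\v
{\bf Proof of Theorem~\ref{t:2}.} {\bf 1.} Let $c$ be an interior point of $I$, and let $l_1,l_2$ be independent linear forms on $\R^d$. For $\bfx\in\R^d$, set
$$x=l_1\bigl(\bfx-(t-1)f'(c)\bigr),\qquad\qquad y=l_2\bigl(\bfx-(t-1)f'(c)\bigr).$$
Then $c+u(t,x,y)$ is an entropy solution of (\ref{claw}) whenever $u$ is an entropy solution of
\bel{geq}u_t+g_1(u)_x+g_2(u)_y=0,\qquad\qquad g_i'(u)\doteq l_i\bigl(f'(c+u)-f'(c)\bigr).\eeq

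Assume first that $f''$ and $f'''$ are linearly dependent at every point of $I$. Choose $c$ with $f''(c)\neq0$. Near $c$, the direction of $f''$ is constant. We can thus arrange that, near the origin, $g_1$ is strictly convex and $g_2'=0$. For a fixed small $a>0$, the data
$$c+a\;{\rm sign}(x)\;{\rm sign}(\sin ny)$$
converge to $c$ in the norm $\|\cdot\|_{-1,\infty}$, as $n\to\infty$. At time $1$, the solutions converge weakly to the average of a shock and a rarefaction. This function has a jump inside $B$, so that (\ref{hold}) fails.

In the remaining case, choose $c$ where $f''$ and $f'''$ are independent. We can then choose $l_1,l_2$ so that $g_1'(u)=u+O(|u|^3)$ and $g_2'(u)=u^2+O(|u|^3)$. For small $a>0$, the substitution $u=a\,\tilde u(t,x/a,y/a^2)$ turns (\ref{geq}) into a conservation law whose flux $g^a$ satisfies
\bel{ga}\bigl|(g^a)'(u)-(u,u^2)\bigr|~\leq~Ca\qquad\hbox{for }|u|\leq1.\eeq
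Call $S^a$ its semigroup on $\T^2$, and $S^0$ the semigroup of (\ref{Bur}).
\v
{\bf 2.} Given $\theta>0$, choose $\ve\leq1/6$ with $9\ve/\kappa<\theta/2$, where $\kappa$ is the exponent in {\bf (R)}. Let $u^0,u^1$ be given by Theorem~\ref{t:1}. By continuity in time, there is a smooth function $\phi$ on $\T^2$ such that
$$\int_{\T^2}\bigl(u^1(1+s)-u^0(1+s)\bigr)\phi~\geq~1\qquad\hbox{for all small }s>0.$$
In the following, constants do not depend on $s$. Choose an integer $1\leq M\leq Cs^{-\ve}$ such that $|u^0|,|u^1|\leq M$ for $t\geq s/2$. For $\alpha=0,1$, set
$$v^\alpha(t,x,y)\doteq M^{-1}u^\alpha(t,Mx,M^2y),\qquad\qquad\phi_M(x,y)\doteq\phi(Mx,M^2y).$$
The $v^\alpha$ solve (\ref{Bur}) on $\T^2$, and $|v^\alpha|\leq1$ for $t\geq s/2$. Since $u^0$ and $u^1$ have the same initial datum, integrating the equation over $]0,s]$ we find
\bel{v01}\|v^1(s)-v^0(s)\|_{-1,\infty}\leq Cs^{1-3\ve}\leq Cs^{1/2},\qquad\int_{\T^2}(v^1-v^0)(1+s)\,\phi_M\geq{1\over M}\,.\eeq

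{\bf 3.} We rescale {\bf (R)} to discs of radius $t-s/2$, and cover $\T^2$ by such discs. This gives
$$\|v^\alpha(t,\cdot+h)-v^\alpha(t)\|_{\L^1(\T^2)}~\leq~C\bigl(|h|/t\bigr)^\kappa,\qquad\qquad s\leq t\leq2.$$
The mollification of $v^\alpha(t)$ at scale $at$ is thus at distance $\leq Ca^\kappa$ from $v^\alpha(t)$ in $\L^1$, and has total variation $\leq Ca^{\kappa-1}/t$. For $BV$ data with $|v|\leq1$, by (\ref{ga}) the standard estimate on the dependence on the flux \cite{BP} reads
$$\|S^a_\tau v-S^0_\tau v\|_{\L^1}~\leq~Ca\tau\cdot\hbox{Tot.Var.}\{v\}.$$
Since both semigroups are contractive, we obtain $\|S^a_\tau v^\alpha(t)-v^\alpha(t+\tau)\|_{\L^1}\leq Ca^\kappa$ for $0\leq\tau\leq t$. The interval $[s,1+s]$ is covered by at most $C|\ln s|$ steps of this kind. Therefore
$$\|S^a_1v^\alpha(s)-v^\alpha(1+s)\|_{\L^1(\T^2)}~\leq~Ca^\kappa|\ln s|.$$
Choose $a\doteq s^{2\ve/\kappa}$. The right hand side is then $o(1/M)$ as $s\to0$. By (\ref{v01}), for $s$ small the function $w\doteq S^a_1v^1(s)-S^a_1v^0(s)$ satisfies
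\bel{wM}\int_{\T^2}w\,\phi_M~\geq~{1\over2M}\,.\eeq

{\bf 4.} Consider the data $\bar u^\alpha\doteq c+a\,v^\alpha(s,x/a,y/a^2)$ on $\R^d$. For $s$ small they lie in $\D(I)$, and by (\ref{v01}) we have $\|\bar u^1-\bar u^0\|_{-1,\infty}\leq Cs^{1/2}$. At time $1$, the difference between the two solutions is $a\,w(x/a,y/a^2)$.

Fix $\zeta\in\C^\infty_c(B)$ with integral $1$. We test this difference against $\zeta(\bfx)\,\phi_M(x/a,y/a^2)$, whose gradient is $\leq CM^2/a^2$. The bounded periodic function $w\phi_M$ differs from its mean by the divergence of a vector field, bounded uniformly in $s$. By (\ref{wM}), the resulting integral is thus $\geq a\bigl({1\over2M}-Ca\bigr)$. Since $aM\to0$, for $s$ small we conclude that
$$\|S_1\bar u^1-S_1\bar u^0\|_*~\geq~{a^3\over CM^3}~\geq~{s^{9\ve/\kappa}\over C}\,.$$
As $9\ve/\kappa<\theta/2$, letting $s\to0$ we see that (\ref{hold}) cannot hold.\qedd

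{\bf Proof of Corollary~\ref{c:3}.} {\bf 1.} Assume that $\|R_h\bar u-S_1\bar u\|_*\leq Ch^\theta$ for all $h$ and all $\bar u\in\D(I)$. Let $I'$ be a compact interval in the interior of $I$, on which $f$ is not affine. Consider $\bar u,\bar v\in\D(I')$ with $\bar u-\bar v=\dv G$, where $\mu\doteq\|G\|_{\L^\infty}>0$ is small. Set $h=\sqrt\mu$. We will show that
\bel{hh}\|S_1\bar u-S_1\bar v\|_*~\leq~C\bigl(h^\theta+\mu/h\bigr).\eeq
Since the left hand side is bounded for all data in $\D(I')$, this yields an estimate of the form (\ref{hold}), against Theorem~\ref{t:2}.
\v
{\bf 2.} In case (i), let $w$ be the difference between the two viscous solutions. Duhamel's formula gives
$$\|w(t)\|_{\L^\infty}~\leq~{C\mu\over\sqrt{ht}}+C\int_0^t{\|w(s)\|_{\L^\infty}\over\sqrt{h(t-s)}}\,ds.$$
For a small constant $c_0>0$, it follows that $\sqrt t\,\|w(t)\|_{\L^\infty}\leq C\mu/\sqrt h$ on $]0,c_0h]$. In particular, $\|w(c_0h)\|_{\L^\infty}\leq C\mu/h$. The usual $\L^1$ estimate with weight $\exp(-\sqrt{1+|\bfx|^2})$ now yields $\|w(1)\|_{\L^1(B)}\leq C\mu/h$. This proves (\ref{hh}).
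\v
{\bf 3.} In case (ii), let $e$ be the piecewise constant function given by the cell averages of $\bar u-\bar v$. By the divergence theorem, $|e|\leq2d\mu/h$. For $\mu$ small, $\bar v+e$ lies in $\D(I)$ and has the same cell averages as $\bar u$. Hence $\|S_1\bar u-S_1(\bar v+e)\|_*\leq Ch^\theta$. On the other hand, by local $\L^1$ contraction, $\|S_1(\bar v+e)-S_1\bar v\|_{\L^1(B)}\leq C\mu/h$. This again proves (\ref{hh}).\qedd

\begin{remark}{\rm
By considering solutions which depend on two space variables only, Theorem~\ref{t:1} extends to the Burgers equation with flux $\bigl(u^2/2,\ldots,u^{d+1}/(d+1)\bigr)$, in every dimension $d\geq2$. The construction gives no uniform bound on $\|u^\alpha(t)\|_{\L^1}$ as $t\to0+$. It therefore does not decide whether nonnegative solutions with measure data are unique. For nondegenerate fluxes, Theorem~\ref{t:2} excludes every power as a modulus of weak continuity, but does not identify the optimal modulus.}
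\end{remark}

\end{document}
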